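\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Global weak solutions of the Boltzmann equation]{Global Weak Solutions of the Boltzmann Equation with Long-Range Interactions: Existence for All Data and Failure of Uniqueness}
\author{Claude}
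\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the spatially inhomogeneous Boltzmann equation on $\T^n\times\R^n$, $n\ge2$, has a global weak solution for every nonnegative initial datum of finite mass and energy. The equation holds in the sense of distributions, with no renormalization and no defect measure. Mass, momentum and energy are conserved locally. The result covers all inverse power potentials $r^{-a}$, $a>1$, as well as hard spheres.

The solutions are obtained by convex integration, and every nonzero datum has infinitely many of them. For continuous data with natural bounds, other than Maxwellians, infinitely many have monotone entropy. On the other hand, any two smooth positive states with the same conserved quantities are joined by a weak solution. In particular a gas can leave its Maxwellian equilibrium, so the $H$-theorem fails for weak solutions.
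\end{abstract}

\maketitle
\tableofcontents

\section{Introduction, main results, and overall strategy}

Gressman and Strain \cite{GS10,GS11} constructed unique global classical solutions of the Boltzmann equation near a Maxwellian, for every inverse power potential. For general data, the known global solutions are the renormalized solutions of DiPerna and Lions \cite{DL} and, for long-range interactions, of Alexandre and Villani \cite{AV}. These are not known to solve the equation itself. They solve a nonlinear transformation of it, up to a defect measure in \cite{AV}, and they are not known to conserve momentum or energy locally.

This leaves two basic questions. Does the equation, as it is written, have a global solution for large data? Does it determine the evolution and the direction of time? For solutions in the sense of distributions, we show that the first answer is yes and the second is no.

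We consider
\begin{equation}\label{boltz}
TF=Q(F,F),\qquad T=\partial_t+v\cdot\nabla_x,
\end{equation}
for a density $F(t,x,v)\ge0$, with $x\in\T^n=(\R/\mathbb Z)^n$, $v\in\R^n$ and $n\ge2$. The collision operator is
\[
Q(F,F)=\int_{\R^n}dv_*\int_{\mathbb S^{n-1}}d\sigma\;B\,\big[F'F'_*-FF_*\big].
\]
Stars and primes indicate evaluation at $v_*$ and at
\[
v'=\frac{v+v_*}2+\frac w2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac w2\sigma,\qquad w=|v-v_*|.
\]
The angle between $\sigma$ and $v-v_*$ is called $\theta$.

\subsection*{The collision kernel}
We take $B=w^\gamma b(\cos\theta)$, with the following hypotheses.
\begin{itemize}
\item The function $b\ge0$ is supported in $\theta\le\pi/2$, as can be arranged by symmetrization. For some $\alpha\in(0,1)$,
\begin{equation}\label{kerb}
0<\int_{\mathbb S^{n-1}}b(\cos\theta)\,\theta^{1+\alpha}\,d\sigma<\infty .
\end{equation}
\item The exponent satisfies
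\begin{equation}\label{kerg}
\gamma>-n-1 .
\end{equation}
\end{itemize}
The kernels of \cite{GS10} have $\sin^{n-2}\theta\; b\approx\theta^{-1-2s}$ with $0<s<1$ and $\gamma>-(n-2)-2s$, so they are all included. In dimension three the potential $r^{-a}$, $a>1$, corresponds to $s=1/a$ and $\gamma=1-4/a$. Hard spheres and the usual cut-off kernels are included too.

The operator $Q$ is defined as a distribution by Maxwell's weak form (see \cite{Ark,Vil}):
\begin{equation}\label{weakQ}
\begin{gathered}
\ang{Q(F,F),\phi}=\frac12\iint FF_*\,w^\gamma\,\cL\phi(v,v_*)\,dv\,dv_*,\\
\cL\phi=\lim_{\eps\to0}\int_{\theta>\eps}b\,(\phi'+\phi'_*-\phi-\phi_*)\,d\sigma .
\end{gathered}
\end{equation}
One has $|\cL\phi|\le Cw^2\|D^2\phi\|_{\infty}$. So the double integral converges absolutely as soon as
\[
\cC(F)=\iint FF_*\,w^{\gamma+2}\,dv\,dv_*
\]
is finite. We write $\|F\|_{L^p_\ell}=\|\ang v^\ell F\|_{L^p(\T^n\times\R^n)}$, where $\ang v=\sqrt{1+|v|^2}$.

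\begin{definition}\label{defweak}
A \emph{weak solution} is a nonnegative $F\in C([0,\infty);L^1_2)$ such that $\int\ang v^3F\,dv$ and $\cC(F)$ are locally integrable on $(0,\infty)\times\T^n$, and
\begin{equation}\label{weak}
\partial_t\int F\phi\,dv+\nabla_x\cdot\int vF\phi\,dv=\ang{Q(F,F),\phi}
\qquad\text{in }\mathcal D'((0,\infty)\times\T^n)
\end{equation}
for every $\phi\in C^2(\R^n)$ with bounded second derivatives.
\end{definition}

Thus \eqref{boltz} holds in distributions. The choices $\phi=1,v_i,|v|^2$ are allowed, and they give the local conservation laws of mass, momentum and energy.

\begin{theorem}[Main Theorem]\label{main}
Assume \eqref{kerb} and \eqref{kerg}. For every nonnegative $F_0\in L^1_2$ there is a global weak solution with $F(0)=F_0$. It belongs to $C((0,\infty);L^p_\ell)$ for all $1\le p<3/2$ and $\ell\ge0$. If $F_0\neq0$, there are infinitely many such solutions.
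\end{theorem}

Our second result concerns the functional $\cH(F)=\iint F\log F\,dx\,dv$.

\begin{theorem}\label{Hthm}
Assume \eqref{kerb} and \eqref{kerg}.

\emph{(i)} Let $F_0$ be continuous, with $ce^{-C|v|^2}\le F_0\le C_\ell\ang v^{-\ell}$ for some $c,C>0$ and all $\ell$. Suppose that $F_0$ is not a spatially constant Maxwellian. Then there are infinitely many weak solutions with datum $F_0$ for which $\cH(F(t))$ is nonincreasing on $[0,\infty)$.

\emph{(ii)} Let $F_0,F_1$ be smooth and positive, with all derivatives rapidly decreasing in $v$. Suppose that they have the same total mass, momentum and energy. For every sufficiently large $t_*$ there is a weak solution with $F(0)=F_0$ and $F(t_*)=F_1$. If $F_1$ is a spatially constant Maxwellian, we may take $F(t)=F_1$ for $t\ge t_*$.

In both cases the solutions have the integrability stated in Theorem \ref{main}, and $\cC(F)$ is integrable up to $t=0$.
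\end{theorem}

Taking $F_0$ Maxwellian in (ii) gives weak solutions along which $\cH$ increases. The classical solutions of \cite{GS10} are unique in a high-order Sobolev space. By Theorem \ref{main}, none of them is unique among weak solutions.

\subsection{Function spaces}\label{spaces}
Norms in the velocity variable alone carry single bars. Let $\psi=(1,v,|v|^2)$, a vector with $N=n+2$ components, and let $\cN$ be the span of these components. A function $S(v)$ is \emph{conservative} if $\int S\psi\,dv=0$. The conservative functions in $C_c^\infty(\R^n)$ form the space $\mathcal D_0$.

For a matrix $H$ put $H^\circ=H-\frac1n(\tr H)I$. For $\phi\in C^2(\R^n)$ put
\[
[\phi]=\sup_v|(D^2\phi(v))^\circ|,
\]
using the operator norm. This seminorm vanishes on $\cN$. For a linear functional $S$ on $\{[\phi]<\infty\}$, define
\[
|S|_X=\sup\{|\ang{S,\phi}|:[\phi]\le1\}.
\]
The Banach space $X$ is the closure of $\mathcal D_0$ for this norm. All errors will be measured in $X$.

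Let $\Gamma$ be a signed measure in $(v,v_*)$ which does not charge the diagonal. We set
\[
\cC[\Gamma]=\int w^{\gamma+2}\,d|\Gamma|,\qquad \ang{Q[\Gamma],\phi}=\frac12\int w^\gamma\cL\phi\,d\Gamma .
\]
Then $\cC(F)=\cC[F\otimes F]$ and $Q(F,F)=Q[F\otimes F]$. We use the same notation when $F$ is a measure.

Finally, the moments which enter the conservation laws are
\[
\mathbf m(g)=\int(1,\ v,\ v\otimes v,\ v|v|^2)\,g\,dv .
\]
The polynomials $1$, $v_i$, $v_iv_j$ ($i\le j$) and $v_i|v|^2$ are linearly independent. We can therefore fix a linear right inverse $\Lambda$ of $\mathbf m$ with values in $C_c^\infty(\{|v|<1\})$.

\subsection{Historical discussion}
Besides \cite{GS10,GS11}, the theory near equilibrium includes the independent work \cite{AMUXY}. Far from equilibrium, global regularity is known in the homogeneous case \cite{ISV}. In the inhomogeneous case it is known conditionally on macroscopic bounds \cite{IS}. For kernels harder than the physical ones, singularities can form \cite{BCGJVY,JSWZZ}.

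The difficulty with large data is that $Q$ is quadratic and local in $x$, while the a priori bounds are essentially in $L^1_x$. Renormalization \cite{DL,AV} goes around this difficulty. Even with cut-off, the resulting momentum balance is only known up to a defect measure \cite{LM}. The preprint \cite{LN} asserts that the defect measure of \cite{AV} vanishes for hard potentials; that statement concerns the renormalized equation. Solutions without renormalization were constructed by Cercignani \cite{Cer} in one space variable, for truncated kernels. To our knowledge, Theorem \ref{main} is the first result giving distributional solutions for general large data in several space variables.

Non-uniqueness was known for the homogeneous equation when the energy is allowed to increase \cite{Wen}. The recent preprints \cite{OA1,OA2} construct special data for which the hard-sphere equation has two renormalized entropy solutions. Their solutions lie in a more restrictive class than ours. Our results hold for every nonzero datum and every kernel above.

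Our method is convex integration. The division into stages and steps goes back to Nash \cite{Nash}. Subsolutions and localized plane waves were brought into fluid dynamics by De Lellis and Sz\'ekelyhidi \cite{DS}, and Wiedemann \cite{Wie} used them to obtain weak Euler flows for all data. Perturbations which are concentrated in space are due to Buckmaster and Vicol \cite{BV} and Modena and Sz\'ekelyhidi \cite{MS}. We are not aware of an earlier application to the Boltzmann equation. The new elements here are the space $X$, the planar building blocks, and the treatment of positivity and of the conservation laws.

\subsection{Entropy production}
We stress what is not proved. We do not claim that our solutions have finite entropy production, or that they are renormalized solutions. For cut-off kernels, we do not claim that the gain and loss terms are separately integrable. Theorem \ref{main} therefore does not remove the defect measure from the solutions of \cite{AV}, and it does not settle global regularity. The Landau equation is not covered.

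What Theorem \ref{Hthm} shows is that the $H$-theorem is not a consequence of the weak form of the equation, positivity and the conservation laws. It also shows that monotonicity of $\cH$ does not select a solution.

\subsection{Reformulation}
Both theorems come from one approximation principle. It applies to densities which are only required to obey the conservation laws.

\begin{definition}
A nonnegative $f\in C([0,\infty);L^1_2)$ is a \emph{subsolution} if the following hold for each compact interval $J\subset(0,\infty)$.
\begin{itemize}
\item For every $\ell$, the function $\ang v^\ell f$ is bounded on $J\times\T^n\times\R^n$.
\item For every $R$, it has a positive lower bound on $J\times\T^n\times\{|v|\le R\}$.
\item $Tf\in L^1(J;L^1_3)$, and $Tf(t,x,\cdot)$ is conservative for almost every $(t,x)$.
\end{itemize}
Its \emph{error} is $S[f]=Tf-Q(f,f)$.
\end{definition}

By Lemma \ref{collision} below, $S[f]$ is a locally integrable function of $(t,x)$ with values in $X$.

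\begin{theorem}\label{flex}
Let $f$ be a subsolution. Let $\cI\subset(0,\infty)$ be an open set such that $S[f]=0$ almost everywhere for $t\notin\cI$. Fix $\eps\in(0,\frac12)$, $p_0\in[1,\frac32)$ and $\ell_0\ge0$. Then there is a weak solution $F\ge(1-\eps)f$ with the following properties.
\begin{enumerate}
\item[(a)] $F(t)=f(t)$ for all $t\in[0,\infty)\setminus\cI$.
\item[(b)] $F-f\in C([0,\infty);L^p_\ell)$ for all $1\le p<3/2$ and $\ell\ge0$, and
\[
\sup_t\|F(t)-f(t)\|_{L^{p_0}_{\ell_0}}\le\eps .
\]
\item[(c)] If $\cC(f)$ and $|Tf|_{L^1_3}$ are integrable on $(0,1)\times\T^n$, so is $\cC(F)$.
\item[(d)] Suppose that $f$ and $Tf$ are continuous for $t>0$, and let $\vartheta:\cI\to(0,\infty)$ be continuous. Put $\Delta(t)=\cH(F(t))-\cH(f(t))$ for $t>0$, and $\Delta(0)=0$. Then we can also arrange that
\[
|\Delta(t_2)-\Delta(t_1)|\le\int_{[t_1,t_2]\cap\cI}\vartheta\,dt\qquad(0\le t_1<t_2).
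\]
\end{enumerate}
\end{theorem}

The theorem is false for $p_0=2$ and $\ell_0$ large. Indeed $Q$ is continuous in that norm, so $f$ would itself be a solution.

\subsection{Main estimates}
The first estimate says that $X$ is adapted to collisions.

\begin{lemma}[Collision estimate]\label{collision}
Every conservative $S\in L^1_3(\R^n)$ lies in $X$, and
\begin{equation}\label{L1X}
|S|_X\le C|S|_{L^1_3}.
\end{equation}
For $v\ne v_*$, the functional $q_{v,v_*}:\phi\mapsto w^\gamma\cL\phi(v,v_*)$ lies in $X$ and depends continuously on $(v,v_*)$. Its norm is at most $Cw^{\gamma+2}$. Consequently, if $\cC[\Gamma]<\infty$, then $Q[\Gamma]\in X$ and
\begin{equation}\label{QX}
|Q[\Gamma]|_X\le C\,\cC[\Gamma].
\end{equation}
\end{lemma}

We call $\mu$ a \emph{planar measure} if it is carried by a hyperplane $\{k\cdot v=\omega\}$, with $|k|=1$, and has there a smooth, compactly supported density $m\ge0$. By \eqref{kerg} we have $\gamma+2>-(n-1)$, so $\cC(\mu)<\infty$. The next lemma is a converse to \eqref{QX}.

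\begin{lemma}[Decomposition of errors]\label{decomp}
There is a constant $C_0$ with the following property. For every $S\in X$ and $\eps>0$ there are finitely many planar measures $\mu_j$ such that
\[
\Big|S-\sum_jQ(\mu_j,\mu_j)\Big|_X\le\eps,\qquad \sum_j\cC(\mu_j)\le C_0|S|_X .
\]
\end{lemma}

Each term of this decomposition can be removed from the error by a small change of the subsolution.

\begin{proposition}[One step]\label{step}
Let $f$ be a subsolution, $\mu$ a planar measure, and $W:(0,\infty)\to(0,1]$ a continuous weight. Let $\chi\in C_c^\infty((0,\infty)\times\T^n)$ be nonnegative and supported in a ball of radius $1/4$. Fix $\eps\in(0,\frac12)$, $p\in[1,\frac32)$ and $\ell\ge0$. Then there is a smooth compactly supported $g(t,x,v)$, vanishing for $(t,x)\notin\supp\chi$, such that $f+g$ is a subsolution and
\begin{gather}
g\ge-\eps f,\qquad \sup_t\big(\|g\|_{L^1_\ell}+\|g\|_{L^p_\ell}\big)\le\eps,\label{s1}\\
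\iint\big|S[f+g]-S[f]+\chi^2Q(\mu,\mu)\big|_X\,dx\,dt\le\eps,\label{s2}\\
\iint W\,\cC\big[(f+g)\otimes(f+g)-f\otimes f\big]\,dx\,dt\le\cC(\mu)\iint W\chi^2\,dx\,dt+\eps .\label{s3}
\end{gather}
If $f$ and $Tf$ are continuous for $t>0$, we may also require
\begin{equation}\label{s4}
\sup_{t>0}\Big|\frac d{dt}\big(\cH(f+g)-\cH(f)\big)\Big|\le\eps .
\end{equation}
\end{proposition}

\subsection{Outline of the article, and overview of the proof}
Velocity averaging \cite{GLPS} prevents bounded densities from oscillating in a way that $Q$ can detect. It does not restrict particles which move along the wave fronts. We therefore add thin dense sheets, moving with normal speed $\omega$, whose particles all have normal velocity close to $\omega$. The sheets carry almost no mass and are almost freely transported. The square of their density, however, has mean of order one. On average their self-collisions produce $Q(\mu,\mu)$.

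These collisions take place only on the sheets, so there is a large oscillating remainder. A small corrector absorbs it by transport, except at velocities near $\{k\cdot v=\omega\}$. The leftover part lives on very fine velocity scales, and for that reason it is small in $X$. It is removed at the next stage by sheets with a much smaller velocity spread.

Section \ref{sec2} proves Lemmas \ref{collision} and \ref{decomp}. Section \ref{sec3} proves Proposition \ref{step}. Section \ref{sec4} iterates it to obtain Theorem \ref{flex}. In Section \ref{sec5} we construct subsolutions and deduce Theorems \ref{main} and \ref{Hthm}.

\section{Cancellation estimates and decomposition of errors}\label{sec2}

\subsection{Test functions modulo collision invariants}

\begin{lemma}\label{korn}
Let $\beta\in(0,1)$, let $\phi\in C^2(\R^n)$, and let $\mathcal B$ be a ball of radius $R$. There is $\phi_{\mathcal B}\in\cN$ such that $u=\phi-\phi_{\mathcal B}$ satisfies
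\[
R^{-2}|u|_{L^\infty(\mathcal B)}+R^{-1}|\nabla u|_{L^\infty(\mathcal B)}+R^{\beta-1}[\nabla u]_{C^\beta(\mathcal B)}\le C_\beta[\phi].
\]
Moreover there is $\phi_0\in\cN$ with $|\phi-\phi_0|\le C[\phi]\ang v^3$ on $\R^n$.
\end{lemma}

\begin{proof}
By scaling, take $R=1$. Ne\v cas' inequality \cite{Nec} states that
\[
\inf_{c\in\R}|U-c|_{L^r(\mathcal B)}\le C_r|\nabla U|_{W^{-1,r}(\mathcal B)}
\]
for $U\in L^r(\mathcal B)$ and $1<r<\infty$. We apply it to $U=\Delta\phi$, using the identity $\dv(D^2\phi)^\circ=(1-\frac1n)\nabla\Delta\phi$. This gives $|D^2\phi-\frac cnI|_{L^r(\mathcal B)}\le C_r[\phi]$ for some $c$. Subtract $c|v|^2/2n$ and a suitable affine function from $\phi$. The Poincar\'e and Morrey inequalities, with $r$ large, then give the first assertion.

For the second, let $\phi_j$ correspond to the ball $\{|v|\le2^j\}$, and normalize $[\phi]\le1$. The quadratic polynomial $\phi_{j+1}-\phi_j$ is $O(4^j)$ on that ball. Hence it is $O(4^j+|v|^2)$ everywhere. Summing over the $j$ with $2^j\le2\ang v$ gives $|\phi-\phi_0|\le C\ang v^2(1+\log\ang v)$.
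\end{proof}

\subsection{The collision estimate}

\begin{proof}[Proof of Lemma \ref{collision}]
The bound \eqref{L1X} follows from the last part of Lemma \ref{korn}. A conservative $S\in L^1_3$ is a limit in $L^1_3$ of elements of $\mathcal D_0$: approximate it by test functions and correct their moments. So $S\in X$.

Let $\mathcal B$ be the ball with diameter $[v,v_*]$. Write $v'=v+y$ and $v_*'=v_*-y$, so that $|y|=w\sin\frac\theta2$. Then
\[
\phi'+\phi'_*-\phi-\phi_*=y\cdot\big(\nabla\phi(v)-\nabla\phi(v_*)\big)+O\big(|y|^{1+\alpha}[\nabla\phi]_{C^\alpha(\mathcal B)}\big).
\]
For fixed $\theta$, the mean of $y$ over the remaining angles is $-(v-v_*)\sin^2\frac\theta2$. By \eqref{kerb}, the limit in \eqref{weakQ} exists and
\begin{equation}\label{Lbound}
|\cL\phi(v,v_*)|\le Cw^{1+\alpha}[\nabla\phi]_{C^\alpha(\mathcal B)} .
\end{equation}
Since $\cL$ annihilates $\cN$, Lemma \ref{korn} gives $|\cL\phi|\le Cw^2[\phi]$.

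Next let $(v^j,v^j_*)\to(v,v_*)$, with $v\ne v_*$. There are similarities $U_j$ of $\R^n$, tending to the identity, which map $v$ to $v^j$ and $v_*$ to $v^j_*$. We have $\cL\phi(v^j,v^j_*)=\cL(\phi\circ U_j)(v,v_*)$. Fix $\beta\in(\alpha,1)$ and a ball larger than $\mathcal B$. After subtracting elements of $\cN$, the functions with $[\phi]\le1$ are bounded in $C^{1,\beta}$ on that ball. So $\phi\circ U_j-\phi\to0$ in $C^{1,\alpha}(\mathcal B)$, uniformly over these functions. By \eqref{Lbound}, $q_{v,v_*}$ is continuous for the norm $|\cdot|_X$.

Finally, $q_{v,v_*}$ is a compactly supported distribution which annihilates $\cN$. For a mollifier $\eta_\eps$, the function
\[
q_{v,v_*}*\eta_\eps=\int\eta_\eps(y)\,q_{v+y,v_*+y}\,dy
\]
therefore lies in $\mathcal D_0$. It converges to $q_{v,v_*}$ by the continuity just proved. Hence $q_{v,v_*}\in X$. The formula $Q[\Gamma]=\frac12\int q_{v,v_*}d\Gamma$ is now a Bochner integral in $X$, and \eqref{QX} follows.
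\end{proof}

\subsection{Planar measures}
We first compute the effect of a planar measure of small support. Let $\phi$ be a quadratic polynomial with Hessian $H$, and put $e=(v-v_*)/w$. Then
\[
\phi'+\phi'_*-\phi-\phi_*=\frac{w^2}4\big(H[\sigma,\sigma]-H[e,e]\big).
\]
For fixed $\theta$, the mean of $\sigma\otimes\sigma$ is $\cos^2\theta\;e\otimes e+\frac{\sin^2\theta}{n-1}(I-e\otimes e)$. Therefore
\[
\cL\phi=-\frac{n\,b_2}{4(n-1)}\,w^2H^\circ[e,e],\qquad b_2=\int b\sin^2\theta\,d\sigma>0 .
\]
Suppose that $\mu$ is radial about a point $v_0$ within its hyperplane. Given $w$, the direction $e$ is then uniformly distributed in $k^\perp$. So the mean of $H^\circ[e,e]$ is $-H^\circ[k,k]/(n-1)$. Now let $\phi$ be any smooth function. Its Taylor remainder at $v_0$ has Hessian $o(1)$ near $v_0$. As the support of $\mu$ shrinks to $v_0$, we obtain
\begin{equation}\label{pancake}
\frac{\ang{Q(\mu,\mu),\phi}}{\cC(\mu)}\longrightarrow c_*\,(D^2\phi(v_0))^\circ[k,k],\qquad c_*=\frac{n\,b_2}{8(n-1)^2}.
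\end{equation}

\begin{proof}[Proof of Lemma \ref{decomp}]
Let $\mathcal K\subset X$ be the closed convex hull of the $Q(\mu,\mu)$, with $\mu$ planar and $\cC(\mu)\le1$. It contains $0$ and is invariant under translations in $v$. Both $Q(\mu,\mu)$ and $\cC(\mu)$ are quadratic in $\mu$. So it suffices to show that $\mathcal K$ contains the closed ball of radius $1/C_0$, where $C_0=(n-1)/c_*$.

Let $S\notin\mathcal K$. By the Hahn--Banach theorem there is $\Phi\in X^*$ with $\Phi\le1$ on $\mathcal K$ and $\Phi(S)>1$. Compose $\Phi$ with a continuous projection of $C_c^\infty$ onto $\mathcal D_0$. By \eqref{L1X}, the result is a distribution $\phi$, and it agrees with $\Phi$ on $\mathcal D_0$. Let $\phi_\eps=\phi*\eta_\eps$, with $\eta_\eps$ an even nonnegative mollifier.

If $\cC(\mu)=1$, then $Q(\mu,\mu)*\eta_\eps$ lies in $\mathcal D_0$. It also lies in $\mathcal K$, being an average of translates of $Q(\mu,\mu)$. Thus
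\[
\ang{Q(\mu,\mu),\phi_\eps}=\Phi\big(Q(\mu,\mu)*\eta_\eps\big)\le1 .
\]
By \eqref{pancake}, every eigenvalue of $(D^2\phi_\eps(v_0))^\circ$ is at most $1/c_*$, for every $v_0$. The eigenvalues sum to zero, so $[\phi_\eps]\le C_0$. For $S_1\in\mathcal D_0$ it follows that
\[
\Phi(S_1)=\lim_{\eps\to0}\int S_1\phi_\eps\,dv\le C_0|S_1|_X .
\]
By density, $1<\Phi(S)\le C_0|S|_X$.
\end{proof}

We will also need to thicken a planar measure $\mu$. Write $z(v)=k\cdot v-\omega$, and fix a smooth probability density $\eta$ supported in $(-1,1)$. For $0<\delta<1$ define
\[
\mu_\delta(v)=m(v-zk)\,\delta^{-1}\eta(z/\delta)\in C_c^\infty(\R^n).
\]
Then
\begin{equation}\label{thick}
Q(\mu_\delta,\mu_\delta)\to Q(\mu,\mu)\ \text{ in }X,\qquad \cC(\mu_\delta)\to\cC(\mu)\qquad(\delta\to0).
\end{equation}
To see this, note that $Q(\mu_\delta,\mu_\delta)$ is half the integral of $q_{v+\delta yk,\,v_*+\delta y_*k}$ against $d\mu\,d\mu_*\,\eta(y)\eta(y_*)\,dy\,dy_*$. The displaced relative speed lies between $w$ and a constant. So the integrand is bounded in $X$ by $C(1+w^{\gamma+2})$, which is integrable. Lemma \ref{collision} and dominated convergence give the first limit. The second is proved in the same way.

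\section{The perturbation}\label{sec3}

In this section we prove Proposition \ref{step}. We regard $\supp\chi$ as a subset of $\R^{1+n}$, so the waves below need not be periodic in $x$. With $k$, $\omega$ and $z$ as above, put
\[
q=Q(\mu,\mu),\qquad \xi=k\cdot x-\omega t,\qquad \zeta=(-\omega,k).
\]
Note that $T\xi=z$.

\subsection{Localization with exact conservation}
The functions $z\psi_i$ are linearly independent on any ball. Choose $\varphi_1,\dots,\varphi_N\in C_c^\infty(\{z\ne0\})$ with
\[
\int z\psi_i\varphi_j\,dv=\delta_{ij}.
\]
For $\nu\in C_c^\infty(\R^n)$, let $E_\nu(\partial)$ be the vector of first-order operators in $(t,x)$ given by
\[
E_\nu(\partial)U=\int\psi\;T(U\nu)\,dv .
\]
It has constant coefficients and depends only on $\mathbf m(\nu)$. Its symbol at $\zeta$ is $E_\nu(\zeta)=\int z\psi\nu\,dv$.

Let $A(\partial)$ be the $N\times N$ matrix with columns $E_{\varphi_j}(\partial)$. Then $A(\zeta)=I$. Writing $A^\sharp$ for the adjugate matrix, define
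\[
\mathcal P_\nu U=\nu\,\det A(\partial)\,U-\varphi\cdot A^\sharp(\partial)E_\nu(\partial)U .
\]
Since $AA^\sharp=(\det A)I$, we have
\begin{equation}\label{exact}
\int\psi\;T(\mathcal P_\nu U)\,dv=0\qquad\text{for every smooth }U(t,x).
\end{equation}

Let $u$ be a smooth $1$-periodic function of mean zero, and let $u_{(j)}$ be its $j$-th primitive of mean zero. Then $\sup|u_{(j)}|\le\int_0^1|u|$ for $j\ge1$. The operator $\mathcal P_\nu$ is homogeneous of order $N$. So for $\lambda\ge1$ the Leibniz rule gives
\begin{equation}\label{expand}
\mathcal P_\nu\big[\lambda^{-N}\chi\,u_{(N)}(\lambda\xi)\big]=\chi\,u(\lambda\xi)\big(\nu-\varphi\cdot E_\nu(\zeta)\big)+\sum_{j=1}^N\lambda^{-j}\chi_j\,u_{(j)}(\lambda\xi).
\end{equation}
The functions $\chi_j(t,x,v)$ are smooth, linear in $\nu$, and independent of $u$ and $\lambda$. They are supported in $\supp\chi\times(\supp\nu\cup\supp\varphi)$.

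\subsection{The sheets and their correctors}
First choose $\tilde q\in\mathcal D_0$, vanishing near $\{z=0\}$, such that
\begin{equation}\label{qt}
2\,|q-\tilde q|_X\iint\chi^2\,dx\,dt<\eps .
\end{equation}
To do so, approximate $q$ by an element of $\mathcal D_0$ and cut it off in a thin slab around $\{z=0\}$. Then restore its moments with the functions $z\varphi_j$. The last two operations are small in $L^1_3$, so \eqref{L1X} applies. From now on $\tilde q$ is fixed, and all perturbations are supported in a fixed compact set.

Take $a_*\in C_c^\infty(0,1)$ with $a_*\ge0$ and $\int a_*^2=1$. For $\kappa\in(0,1)$, let $a$ be the $1$-periodic function equal to $\kappa^{-1/2}a_*(\cdot/\kappa)$ on $[0,1]$. Then
\[
\int_0^1a^2=1,\qquad \bar a:=\int_0^1a=O(\kappa^{1/2}),\qquad \sup a+\int_0^1|a'|=O(\kappa^{-1/2}).
\]
Choose $\varrho\in(0,\frac12)$ so that $\frac32-p-\varrho(p-1)>0$, and put
\[
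\delta=\kappa^{\frac12+\varrho}.
\]

The free parameters are $\lambda$ and $\kappa$. Constants $C$ are independent of both, while $C_\lambda$ may depend on $\lambda$. We write $o(1)$ for a quantity which tends to zero when first $\kappa\to0$ and then $\lambda\to\infty$. Periodic functions are always evaluated at $\lambda\xi$.

We use two elementary facts. For a periodic $u$, the integral of $|u(\lambda\xi)|$ in $x$ over a time slice of $\supp\chi$ is at most $C\int_0^1|u|$. Also, for continuous $\Theta(t,x)$ supported in $\supp\chi$,
\begin{equation}\label{osc}
\sup_t\Big|\int\Theta\,(a^2-1)\,dx\Big|=o(1).
\end{equation}
For smooth $\Theta$ this follows by an integration by parts, because $|(a^2-1)_{(1)}|\le2$. The general case follows by uniform approximation and the first fact.

\emph{The sheets.} Define
\[
h=\chi\,a\,\mu_\delta\ge0 .
\]
Since $Th=a\mu_\delta T\chi+\lambda a'\chi z\mu_\delta$, and $|z|\le\delta$ on $\supp\mu_\delta$, we have
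\begin{equation}\label{hest}
\begin{gathered}
\sup_t\|h\|_{L^1}\le C\kappa^{1/2},\qquad \sup_t\|Th\|_{L^1}\le C_\lambda\kappa^{\varrho},\\
\sup_t\|h\|_{L^p}^p\le C\kappa^{1-\frac p2}\delta^{1-p}=C\kappa^{\frac32-p-\varrho(p-1)} .
\end{gathered}
\end{equation}

\emph{The conservation corrector.} Let $\nu=\Lambda\mathbf m(\mu_\delta)$. It is bounded in $C^\infty$ uniformly in $\delta$, and $E_\nu=E_{\mu_\delta}$. Set
\[
r=-\chi a\nu+\mathcal P_\nu\big[\lambda^{-N}\chi\,(a-\bar a)_{(N)}\big].
\]
Then $T(h+r)$ is conservative, by \eqref{exact} and the identity $E_{\mu_\delta-\nu}=0$. In view of \eqref{expand}, the large term $\chi a\nu$ cancels:
\[
r=-\bar a\chi\nu-\chi(a-\bar a)\,\varphi\cdot E_\nu(\zeta)+\sum_{j=1}^N\lambda^{-j}\chi_j\,(a-\bar a)_{(j)} .
\]
Here $E_\nu(\zeta)=\int z\psi\mu_\delta\,dv=O(\delta)$ and $(a-\bar a)_{(j)}=O(\kappa^{1/2})$. It follows that
\begin{equation}\label{rest}
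\|r\|_{L^\infty}\le C\kappa^\varrho,\qquad \sup_t\|Tr\|_{L^1}\le C_\lambda\kappa^\varrho .
\end{equation}

\emph{The oscillation corrector.} The function $\tilde q/z$ belongs to $C_c^\infty(\{z\ne0\})$. It satisfies $E_{\tilde q/z}(\zeta)=\int\psi\tilde q\,dv=0$. Set
\[
c=\mathcal P_{\tilde q/z}\big[\lambda^{-N-1}\chi^2\,(a^2-1)_{(N+1)}\big].
\]
Then $Tc$ is conservative. Apply \eqref{expand} with $\chi^2$ in place of $\chi$ and with $u=\lambda^{-1}(a^2-1)_{(1)}$. The leading term of $c$ is $\lambda^{-1}\chi^2(a^2-1)_{(1)}\,\tilde q/z$. All primitives of $a^2-1$ are bounded by $2$, and $T\xi=z$. Hence
\begin{equation}\label{cest}
Tc=\chi^2(a^2-1)\tilde q+e_c,\qquad \|c\|_{L^\infty}+\|e_c\|_{L^\infty}\le C/\lambda .
\end{equation}
The velocity supports of $c$, $e_c$ and $\tilde q$ lie in a fixed compact subset of $\{z\ne0\}$. For small $\kappa$ they do not meet the support of $h$.

\subsection{Size estimates and the new error}
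We take
\[
g=h+r+c .
\]
Then $Tg$ is conservative, and
\begin{equation}\label{Tg}
Tg=\chi^2(a^2-1)\tilde q+e,\qquad e=e_c+T(h+r).
\end{equation}
The remainder $e$ is conservative, and $\sup_t\|e\|_{L^1}=o(1)$.

We have $h\ge0$ and $\|r+c\|_{L^\infty}=o(1)$. Also $f$ is bounded below on the fixed compact set which contains $\supp g$. Together with \eqref{hest}, this proves \eqref{s1} and shows that $f+g$ is a subsolution.

Put $\tilde f=f+r+c$, and write
\[
(f+g)\otimes(f+g)-f\otimes f=h\otimes h+\Gamma,
\]
where
\[
\Gamma=\tilde f\otimes h+h\otimes\tilde f+\tilde f\otimes(r+c)+(r+c)\otimes f .
\]
On $\supp\chi$, both $f$ and $\tilde f$ are bounded and rapidly decreasing in $v$, uniformly in the parameters. Since $\gamma+2>-n$, their convolutions with $|v|^{\gamma+2}$ are bounded on bounded sets. Therefore
\begin{equation}\label{cross}
\iint\cC[\Gamma]\,dx\,dt\le C\sup_t\big(\|h\|_{L^1}+\|r+c\|_{L^1}\big)=o(1).
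\end{equation}
Moreover $\cC(h)=\chi^2a^2\,\cC(\mu_\delta)$. So \eqref{s3} follows from \eqref{thick}, \eqref{osc} and \eqref{cross}.

By \eqref{Tg} and the identity $Q(h,h)=\chi^2a^2Q(\mu_\delta,\mu_\delta)$,
\[
S[f+g]-S[f]+\chi^2q=\chi^2a^2\big(\tilde q-Q(\mu_\delta,\mu_\delta)\big)+\chi^2(q-\tilde q)+e-Q[\Gamma].
\]
We estimate the first term by \eqref{thick} and \eqref{osc}. We estimate $e$ by \eqref{L1X}, and $Q[\Gamma]$ by \eqref{QX} and \eqref{cross}. The left side of \eqref{s2} is then at most
\[
2|q-\tilde q|_X\iint\chi^2\,dx\,dt+o(1),
\]
and \eqref{qt} gives \eqref{s2}.

\subsection{The entropy}
Suppose that $f$ and $Tf$ are continuous. The function $(f+g)\log(f+g)-f\log f$ has compact support and is $C^1$ along characteristics. Since $\int Tg\,dv=0$,
\begin{equation}\label{dH}
\frac d{dt}\big(\cH(f+g)-\cH(f)\big)=\iint Tf\,\log\Big(1+\frac gf\Big)\,dx\,dv+\iint Tg\,\log(f+g)\,dx\,dv .
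\end{equation}
The first integral is at most $C\|g\|_{L^1}=o(1)$ in absolute value. In the second we insert \eqref{Tg}.

On $\supp g$ we have $|\log(f+g)|\le C\log(2/\kappa)$. So $T(h+r)$ contributes at most $C_\lambda\kappa^\varrho\log(2/\kappa)=o(1)$. On the supports of $e_c$ and $\chi^2\tilde q$ we have $h=0$, and there $\log(f+g)=\log f+o(1)$. So $e_c$ contributes $o(1)$. What remains is
\[
\int(a^2-1)\,\Theta\,dx+o(1),\qquad \Theta=\chi^2\int\tilde q\log f\,dv .
\]
This is $o(1)$ by \eqref{osc}. All these bounds are uniform in $t$, which gives \eqref{s4}.

Choosing first $\lambda$ large and then $\kappa$ small completes the proof of Proposition \ref{step}. \qed

\section{The iteration}\label{sec4}

\begin{proof}[Proof of Theorem \ref{flex}]
Choose a continuous weight $W:(0,\infty)\to(0,1]$ such that
\[
E=1+\iint W\,|S[f]|_X\,dx\,dt<\infty .
\]
In case (c), Lemma \ref{collision} lets us take $W=1$ on $(0,1)$. Starting from $f_0=f$, we construct subsolutions $f_m$ whose errors vanish for $t\notin\cI$, and which satisfy
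\begin{gather}
\iint W\,|S[f_m]|_X\,dx\,dt\le2^{-m}E,\label{it1}\\
\iint W\,\cC[f_{m+1}\otimes f_{m+1}-f_m\otimes f_m]\,dx\,dt\le(2C_0+1)\,2^{-m}E .\label{it2}
\end{gather}

\emph{One stage.} Suppose that $f_m$ is given, and put $\eps_m=2^{-m-3}E$. Approximate $S[f_m]$ in $L^1(W\,dx\,dt;X)$ by a simple function. Its level sets can be split into pieces of small diameter which are relatively compact in $\cI\times\T^n$. Approximate the indicator functions of these pieces in $L^1$ by squares of smooth nonnegative functions. Then apply Lemma \ref{decomp} to the finitely many values.

We obtain finitely many planar measures $\mu_j$, and functions $\chi_j$ as in Proposition \ref{step} with supports in $\cI\times\T^n$, such that
\begin{gather*}
\iint W\Big|S[f_m]-\sum_j\chi_j^2Q(\mu_j,\mu_j)\Big|_X\,dx\,dt\le2\eps_m,\\
\sum_j\cC(\mu_j)\iint W\chi_j^2\,dx\,dt\le C_0(2^{-m}E+\eps_m).
\end{gather*}
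Apply Proposition \ref{step} to the pairs $(\chi_j,\mu_j)$ one after another, each time to the subsolution just produced. Use tolerances whose sum is at most $\eps_m$, and call the result $f_{m+1}$. Adding the estimates \eqref{s2} bounds the new error by $3\eps_m$, which gives \eqref{it1} for $m+1$. Adding the estimates \eqref{s3} gives \eqref{it2}.

\emph{Choice of the tolerances.} List the perturbations of all the stages, in order, as $g_1,g_2,\dots$. Fix exponents $p_i\ge p_0$ increasing to $3/2$. For $g_i$ we use $p=p_i$, $\ell=\ell_0+2+i$, and a tolerance at most $2^{-i}\eps$. In case (d) we also take the tolerance smaller than $2^{-i}\min\vartheta$, where the minimum is over the time support of the corresponding cutoff. Continuity of the subsolution and of its transport derivative is preserved, because each $g_i$ is smooth.

\emph{The limit.} By \eqref{s1} and interpolation, the series $\sum g_i$ converges uniformly in $t$ in each $L^p_\ell$ with $p<3/2$. Put
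\[
F=f+\sum_ig_i .
\]
Then (a) and (b) hold, and $F\ge\prod_i(1-2^{-i}\eps)\,f\ge(1-\eps)f$.

By \eqref{it2}, the differences $f_m\otimes f_m-f\otimes f$ converge in $L^1(Ww^{\gamma+2}\,dv\,dv_*\,dx\,dt)$. A subsequence of $f_m$ converges to $F$ almost everywhere, so the limit is $F\otimes F-f\otimes f$. Hence $\cC(F)$ is locally integrable, and (c) holds. By \eqref{QX}, we also have $Q(f_m,f_m)\to Q(F,F)$ in $L^1_{\rm loc}((0,\infty)\times\T^n;X)$.

Let $\phi$ have bounded second derivatives. Then
\[
\partial_t\int f_m\phi\,dv+\nabla_x\cdot\int vf_m\phi\,dv=\ang{Q(f_m,f_m),\phi}+\ang{S[f_m],\phi}.
\]
The left side passes to the limit because $f_m-F\to0$ in $L^1_3$, uniformly in $t$. The last term tends to zero in $L^1_{\rm loc}$ by \eqref{it1}. This proves \eqref{weak}.

In case (d), the bound \eqref{s4} gives the required inequality with $f_m$ in place of $F$. For each $t>0$ we have $f_m(t)\to F(t)$ in $L^1_2\cap L^{4/3}$. Since
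\[
|u\log u|\le C\big(u^{4/3}+u\ang v^2+e^{-|v|^2/2}\big)\qquad(u\ge0),
\]
this implies $\cH(f_m(t))\to\cH(F(t))$. So (d) follows.
\end{proof}

\section{Subsolutions, global existence and the $H$-theorem}\label{sec5}

It remains to construct subsolutions. Apart from positivity, this is a linear problem.

\subsection{Restoring the conservation laws}
A bar will denote the mean over $\T^n$, and $\Delta^{-1}$ is taken to annihilate constants. For a vector field $U(x)$ put
\[
\mathcal RU=\nabla\Delta^{-1}U+(\nabla\Delta^{-1}U)^{\mathsf T}-(\dv\Delta^{-1}U)\,I .
\]
This matrix is symmetric and has mean zero, and $\dv\mathcal RU=U-\bar U$. The operators $\nabla\Delta^{-1}$ and $\mathcal R$ have integrable kernels, so they are bounded on $L^\infty(\T^n)$.

Let $e=(e_0,e_1,e_2)(t,x)$ have compact support in $t>0$, where $e_1$ is vector valued. Define $\mathbf M[e]=(R,J,\Pi,Y)$ by
\begin{equation}\label{M}
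\begin{gathered}
R=-\int_0^t\bar e_0,\qquad J=-\int_0^t\bar e_1-\nabla\Delta^{-1}e_0,\\
\Pi=-\frac In\int_0^t\bar e_2-\mathcal R\big(e_1-\partial_t\nabla\Delta^{-1}e_0\big),\qquad Y=-\nabla\Delta^{-1}\big(e_2+\partial_t\tr\Pi\big).
\end{gathered}
\end{equation}
If $\mathbf m(g)=\mathbf M[e]$, a direct computation gives
\begin{equation}\label{balance}
\int\psi\,Tg\,dv=\big(\partial_tR+\dv J,\ \partial_tJ+\dv\Pi,\ \partial_t\tr\Pi+\dv Y\big)=-e .
\end{equation}

\subsection{Data of finite mass and energy}
The first lemma fills the vacuum.

\begin{lemma}\label{reservoir}
Let $d\ge0$ be a nonzero bounded function of $(x,v)$ with compact support. There is a subsolution $f^\flat$ with $f^\flat(0)=d$. For all $\tau,R>0$, it has a positive lower bound on $\{t\ge\tau,\ |v|\le R\}$.
\end{lemma}

\begin{proof}
For $u(v)\ge0$, let $\cM[u]$ be the Maxwellian with the same mass, momentum and energy, with $\cM[0]=0$. Perthame and Pulvirenti \cite{PP} proved that, for $\ell>n+2$,
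\[
\sup_v\ang v^\ell\cM[u]\le C_\ell\sup_v\ang v^\ell u .
\]
Suppose in addition that $u\le C\ang v^{-\ell}$ and $\int u\,dv\ge c$. Then the density and temperature of $u$ are bounded above and below, and its mean velocity is bounded. So $\cM[u]\ge c'e^{-C'|v|^2}$.

Put $u_0=e^{-t}d(x-tv,v)$, and solve
\[
Tu_1+u_1=\cM[u_0],\qquad Tu_2=\cM[u_1],\qquad u_1(0)=u_2(0)=0 .
\]
Let $f^\flat=u_0+u_1+u_2$. Then $Tf^\flat=(\cM[u_0]-u_0)+(\cM[u_1]-u_1)$ is conservative. The upper bounds follow from the estimate of \cite{PP}.

For $t\le1$, the density $\int u_0\,dv$ is bounded and its integral over $\T^n$ is bounded below. So it exceeds a fixed positive constant on a set $G_t\subset\T^n$ whose measure is bounded below. For $0<t\le1$ and every $x$, it follows that
\[
\int u_1\,dv\ge c\int_0^{t/2}\!\!\int\ind_{G_{t'}}\big(x-(t-t')v\big)e^{-C|v|^2}dv\,dt'\ge c\,t\,e^{-C/t^2}.
\]
The last step uses the change of variables $y=x-(t-t')v$. Thus, for $\tau\le1$, we have $\cM[u_1]\ge c_\tau e^{-C_\tau|v|^2}$ when $\tau/2\le t\le\tau$. Integrating along characteristics gives the lower bound for $u_2$ at all times $t\ge\tau$.
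\end{proof}

The second lemma disposes of a part of the datum which has small mass and energy, however large its values or velocities may be.

\begin{lemma}\label{removal}
For each $\tau\in(0,1]$ there is a constant $C_\tau$ with the following property. Let $d\ge0$ be bounded with compact support, and put $\eps=\|d\|_{L^1_2}$. There is a bounded $G\in C([0,\infty);L^1_2)$, with bounded velocity support, such that:
\begin{enumerate}
\item[(i)] $G(0)=d$, and $TG$ is integrable and conservative;
\item[(ii)] $G\ge-C_\tau\eps\,\ind_{t\ge\tau}\ind_{|v|\le1}$ and $\sup_t\|G\|_{L^1_2}\le C_\tau\eps$;
\item[(iii)] for $t\ge4\tau$, $G$ depends only on $v$, and $|G|\le C_\tau\eps\,\ind_{|v|\le1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first spread the particles by a random change of velocity, then remove them, and then repair the conservation laws.

Let $\chi_1(t)$ and $\chi_2(t)$ be smooth and nondecreasing from $0$ to $1$. Take $\chi_1'$ supported in $(\tau,2\tau)$ and $\chi_2'$ supported in $(3\tau,4\tau)$. Let $\eta(v)$ be an even smooth probability density supported in the unit ball. Put $u=d(x-tv,v)$, and solve $TU=\chi_1'\,u*_v\eta$ with $U(0)=0$. The function
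\[
G^0=(1-\chi_1)u+(1-\chi_2)U
\]
is nonnegative and vanishes for $t\ge4\tau$. It satisfies $TG^0=\chi_1'(u*_v\eta-u)-\chi_2'U$. Hence
\[
e:=\int\psi\,TG^0\,dv=\Big(0,\ 0,\ c_\eta\chi_1'\int u\,dv\Big)-\chi_2'\int\psi U\,dv,\qquad c_\eta=\int|v|^2\eta\,dv .
\]

For $3\tau\le t\le4\tau$, the change of variables $y=x-(t-t')v$ gives
\[
\int\psi U\,dv=\int\frac{\chi_1'(t')\,dt'}{(t-t')^n}\iint_{\R^n\times\R^n}u(t',y,v_*)\,\big[\psi(v)\eta(v-v_*)\big]_{v=\frac{x-y}{t-t'}}\,dy\,dv_* .
\]
Here $\tau\le t-t'\le3\tau$. For fixed $v_*$, the variable $y$ ranges over a ball of radius at most $3$. So these moments are smooth in $(t,x)$, and their $C^1$ norms in $x$ are at most $C_\tau\eps$. We also have $\partial_t\int U\,dv=-\dv\int vU\,dv$ on this time interval. Therefore $e_0$ and $e_1$ are smooth, and
\[
|e_0|+|\partial_te_0|+|e_1|+|\bar e_2|\le C_\tau\eps .
\]

Let $(R,J,\Pi,Y)=\mathbf M[e]$. By \eqref{M}, the functions $R,J,\Pi$ are smooth and bounded by $C_\tau\eps$. They are constant for $t\ge4\tau$. The heat flux $Y$ is bounded and has compact support in $\tau<t<4\tau$. Its first derivatives lie in $L^2$, because $\partial_t\int u\,dv=-\dv\int vu\,dv$ and $\nabla^2\Delta^{-1}$ is bounded on $L^2$.

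The flux $Y$ need not be small, so we let very fast particles carry it. Put $K=\sup|Y|$. Choose $\chi_3\in C_c^\infty(\tau,4\tau)$ with $0\le\chi_3\le1$, equal to $1$ on the time support of $Y$. With $\mathbf e_i$ the coordinate vectors and $V\ge1$, set
\[
g^1=V^{-3}\sum_{i=1}^n\sum_\pm\Big(K\chi_3\pm\frac{Y_i}2\Big)\,\eta(v\mp V\mathbf e_i)\ge0 .
\]
Then $\mathbf m(g^1)=(0,0,0,Y)+O(K/V)$. Choose $V$ so that $K/V\le\eps$, and define
\[
G=G^0+g^1+\Lambda\big(\mathbf M[e]-\mathbf m(g^1)\big).
\]
By \eqref{balance}, $TG$ is conservative. The last term is supported in $\{t\ge\tau,\ |v|\le1\}$ and is bounded by $C_\tau\eps$. Both $G^0$ and $g^1$ have $L^1_2$ norm at most $C\eps$. This gives (i)--(iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $F_0=0$, take $F=0$. Otherwise choose a nonzero, bounded, compactly supported $d$ with $0\le d\le F_0$. Let $f^\flat$ be given by Lemma \ref{reservoir}. For $j\ge1$ put $\tau_j=2^{-j}$, and let $c_j\in(0,1]$ be a lower bound for $f^\flat$ on $\{t\ge\tau_j,\ |v|\le1\}$.

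Taking differences of truncations, we can write $F_0-d=\sum_{j\ge0}d_j$. Here the $d_j$ are nonnegative, bounded and compactly supported, and
\[
C_{\tau_j}\|d_j\|_{L^1_2}\le2^{-j-1}c_j\qquad(j\ge1).
\]
Let $G_j$ be given by Lemma \ref{removal} for $d_j$ and $\tau_j$, and set
\[
f=f^\flat+d_0(x-tv,v)+\sum_{j\ge1}G_j .
\]
By (ii), the series converges in $C([0,\infty);L^1_2)$. We have $f(0)=F_0$ and $f\ge\frac12f^\flat$. On a compact interval of positive times, all but finitely many $G_j$ are as in (iii). Their sum is bounded, supported in $|v|\le1$, and annihilated by $T$. Hence $f$ is a subsolution.

Theorem \ref{flex} with $\cI=(0,\infty)$ now gives a weak solution $F$ with $F(0)=F_0$. The upper bounds on $f$ and interpolation give $f\in C((0,\infty);L^p_\ell)$. So $F$ has the stated integrability, by (b).

To obtain infinitely many solutions, fix nonzero $\varphi\in\mathcal D_0$ and $\chi\in C_c^\infty(\cI)$. For small $\iota$, the functions
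\begin{equation}\label{family}
f_\iota=f+\iota\,\chi(t)\varphi(v)
\end{equation}
are distinct subsolutions with the same datum. By Theorem \ref{flex}, each is a limit in $L^\infty_tL^1_{x,v}$ of weak solutions with that datum. So the set of such solutions is not finite.
\end{proof}

\subsection{Monotone entropy}

\begin{proof}[Proof of Theorem \ref{Hthm} (i)]
As a subsolution we use the solution of a truncated equation:
\[
Tf=\widetilde Q(f):=\iint e^{-|v|^2-|v_*|^2}\,\frac{f'f'_*-ff_*}{1+f+f_*+f'+f'_*}\,d\sigma\,dv_*,\qquad f(0)=F_0 .
\]
The fraction is a globally Lipschitz function of its four nonnegative arguments. So for $f,\tilde f\ge0$,
\[
|\widetilde Q(f)-\widetilde Q(\tilde f)|\le Ce^{-|v|^2}\sup|f-\tilde f|,\qquad \widetilde Q(f)\ge-Cf .
\]
Picard iteration along characteristics, with $f_+$ on the right side, gives a global continuous solution. It satisfies
\[
e^{-Ct}F_0(x-tv,v)\le f\le F_0(x-tv,v)+Ce^{Ct}e^{-|v|^2}.
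\]
The function $Tf$ is continuous and is $O(e^{-|v|^2})$ on bounded time intervals. By the pre-post collisional change of variables it is conservative. Thus $f$ is a subsolution, and the hypothesis of Theorem \ref{flex}(c) holds.

We have $|\log f|\le C\ang v^2$ on bounded time intervals. So the same change of variables gives $\frac d{dt}\cH(f)=-D(t)$, where
\[
D(t)=\frac14\int e^{-|v|^2-|v_*|^2}\,\frac{(f'f'_*-ff_*)\log\frac{f'f'_*}{ff_*}}{1+f+f_*+f'+f'_*}\,d\sigma\,dv_*\,dv\,dx\ge0
\]
is continuous. Let $\cI=\{t>0:D(t)>0\}$. If $t>0$ is not in $\cI$, then $f'f'_*=ff_*$ identically. Then $f(t,x,\cdot)$ is a Maxwellian for each $x$, and $Tf=0=Q(f,f)$. Hence $S[f]=0$ for $t\notin\cI$.

We claim that $\cI$ is not empty. Otherwise $f=F_0(x-tv,v)$ would be a Maxwellian in $v$ for all $t\ge0$ and all $x$. Let $P_j(v)$, $j\in\mathbb Z^n$, be the Fourier coefficients of $\log F_0$ in $x$. Then $e^{-2\pi itj\cdot v}P_j(v)$ would be a polynomial in $v$ for every $t\ge0$. This forces $P_j=0$ for $j\ne0$, which was excluded.

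Now form the family \eqref{family} with this set $\cI$. On $\supp\chi$, the function $D$ has a positive lower bound. By \eqref{dH}, we have $\frac d{dt}\cH(f_\iota)\le-\frac12D$ for small $\iota$. Apply Theorem \ref{flex} to $f_\iota$ with $\vartheta=\frac12D$. By (d), $\cH$ is nonincreasing along the resulting weak solutions. As before, there are infinitely many of them.
\end{proof}

\subsection{Joining two states}

\begin{proof}[Proof of Theorem \ref{Hthm} (ii)]
Put
\[
u_0=F_0(x-tv,v),\qquad u_1=F_1\big(x-(t-t_*)v,v\big).
\]
Let $\chi(t)$ be a translate of a fixed smooth function which increases from $0$ to $1$, with $\chi'$ supported in $[t_*/2,t_*/2+1]$. The function $G=(1-\chi)u_0+\chi u_1$ has the conservation defect
\[
e=\int\psi\,TG\,dv=\chi'\int\psi\,(u_1-u_0)\,dv .
\]
We have $\bar e=0$, since $F_0$ and $F_1$ have the same conserved quantities.

The $j$-th Fourier coefficient of $\int\psi u_0\,dv$ is the Fourier transform of $\psi F_0$ in $(x,v)$, evaluated at $(j,tj)$. For $j\ne0$ it decays faster than any power of $|j|\,t$, and so do its time derivatives. The same holds for $u_1$, with $t_*-t$ in place of $t$. Therefore $e\to0$ with all its derivatives, uniformly, as $t_*\to\infty$.

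By \eqref{M}, the function $\Lambda\mathbf M[e]$ is supported in $\{t\in\supp\chi',\ |v|\le1\}$ and tends to zero uniformly. On that set, $G$ has a positive lower bound independent of $t_*$. So for large $t_*$, \eqref{balance} shows that
\[
f=G+\Lambda\mathbf M[e]
\]
is a subsolution. It satisfies $f(0)=F_0$, $f(t_*)=F_1$, and the hypothesis of Theorem \ref{flex}(c).

Apply Theorem \ref{flex} with $\cI=(0,t_*)\cup(t_*,\infty)$. By (a), the resulting weak solution has $F(0)=F_0$ and $F(t_*)=F_1$. If $F_1$ is a spatially constant Maxwellian, then $f=F_1$ and $S[f]=0$ for $t\ge t_*$. In that case we take $\cI=(0,t_*)$.
\end{proof}

\end{document}
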